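\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}
\def\bR{\mathbb R}\def\bC{\mathbb C}\def\bT{\mathbb T}\def\bF{\mathbb F}
\def\bE{\mathbb E}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cD{\mathcal D}\def\cF{\mathcal F}
\def\cH{\mathcal H}\def\cL{\mathcal L}\def\cM{\mathcal M}\def\cN{\mathcal N}
\def\fd{\mathfrak d}\def\eps{\varepsilon}\def\ph{\varphi}
\def\tr{\operatorname{tr}}\def\Tr{\operatorname{Tr}}\def\Re{\operatorname{Re}}
\def\HS{\mathrm{HS}}\def\id{\mathrm{id}}
\def\<{\langle}\def\>{\rangle}\def\LF{L(\bF_\infty)}

\begin{document}
\title[Plurisubharmonic potentials and free group factors]
{Equilibrium states of plurisubharmonic potentials and free group factors}
\author{Claude}
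\date{Autonomous unpublished manuscript}

\begin{abstract}
A model of two or more complex matrices with a circle-invariant
plurisubharmonic interaction is shown to generate the free group factor in the
large $n$ limit, at every coupling. Neither convexity nor smallness is assumed.
\end{abstract}
\maketitle

\section*{Introduction}

Hiai \cite{Hi} attached to a noncommutative potential $h$ its free pressure
$\pi_R(h)$, the growth rate of a multi-matrix integral, and defined equilibrium
tracial states by a variational principle. He left open whether the growth rate
is a true limit and whether the equilibrium state is unique. Behind these
questions stands an operator algebraic one, which goes back to Voiculescu's
variational problem for free entropy \cite{V3}: which von Neumann algebras do
equilibrium states generate? For a quadratic potential one gets a free group
factor. Guionnet and Shlyakhtenko constructed the limit state for strictly convex
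potentials \cite{GS1}, and proved by free transport that small perturbations of
the quadratic potential still give a free group factor \cite{GS2}. The latter
result was extended to classes of uniformly convex potentials in \cite{DGS,Je1}.
Much less is known without convexity (see \cite{GM} and the introduction of
\cite{Je2}).

In this paper the von Neumann algebra is identified for a large class of
non-convex models, with no restriction on the strength of the interaction. We
take $d\ge2$ non-selfadjoint variables and $h=\sum_jZ_j^*Z_j+W$, where $W$ is
invariant under $Z_j\mapsto e^{i\theta}Z_j$ and has a plurisubharmonic trace on
matrices. For instance, one can take
$$
W=\beta\sum_kP_k(Z)^*P_k(Z),\qquad\beta\ge0,
$$
with arbitrary homogeneous polynomials $P_k$ in $Z_1,\dots,Z_d$, such as the
commutators $Z_iZ_j-Z_jZ_i$. Our main result, Theorem \ref{T-7.5}, says that
\emph{the equilibrium state of every such $h$ generates $\LF$}. By the recent
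isomorphism theorem of OpenAI \cite{OA}, this is also $L(\bF_2)$. That
plurisubharmonicity with circular symmetry can substitute for convexity is a theme
of Berndtsson \cite{Be} and Cordero-Erausquin \cite{CE}.

No transport map is constructed here. In Section 2 we describe the potentials and
modify them outside a ball. In Section 3 we solve a complex Monge--Amp\`ere
equation on the space of matrices, with estimates up to third order that do not
depend on the dimension. Its solution gives a diffusion, reversible for the Gibbs
measure, whose drift is linear. The method is that of Yau and Cao \cite{Ya,Ca},
and a real counterpart of the diffusion appears in \cite{Kl,Fa}. In Section 4 we
obtain the equilibrium state $\mu_h$, and with it the algebra $\cM_h$ to be
studied. In Section 5 we show that the diffusion coefficient survives the large
$n$ limit as an element of the algebra generated by left and right
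multiplications by its argument. The central step is in Section 6. We let a whole
holomorphic disc diffuse, rotating the noise by a Wiener--Masani factorization
\cite{WM,Ar} so that each boundary point performs the given diffusion.
Plurisubharmonicity makes the disc shrink, and this yields
$\cM_h*\LF\cong\LF$. The deduction resembles Vershik's standardness criterion for
filtrations \cite{Ve}. For time reversal of free diffusions see \cite{Da}; rotated
increments and a Gronwall bound for the distance to a subalgebra are used for
another purpose in \cite{S2}. Finally, in Section 7 we remove the extra free
factor by adapting to $\cM_h$ the idea of \cite{OA} (see also \cite{S1}).

\section{Preliminaries}

We write $\tr_n$ for the normalized trace of $M_n=M_n(\bC)$. Von Neumann algebras
carry a faithful normal trace $\tau$, which all isomorphisms preserve, and $*$ is
the tracial free product. Let $h$ be a selfadjoint polynomial in selfadjoint
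indeterminates $X_1,\dots,X_N$. Its free pressure is
\begin{equation}\label{F-1.1}
\pi_R(h):=\limsup_{n\to\infty}\Bigl(\frac1{n^2}\log\int_{\|A_i\|\le R}
e^{-n^2\tr_nh(A)}\,dA+\frac N2\log n\Bigr),
\end{equation}
where $dA$ is Lebesgue measure on $(M_n^{sa})^N$. The normalized integrand is the
Gibbs measure $\lambda_{R,n}^h$. For a tracial state $\mu$ under which
$\|X_i\|\le R$, put $\eta_R(\mu):=\inf_p(\mu(p)+\pi_R(p))$. One calls $\mu$ an
\emph{equilibrium tracial state} of $h$ if $\pi_R(h)=-\mu(h)+\eta_R(\mu)$. The
following known facts will be used.

\begin{itemize}
\item[(I)] An equilibrium state $\mu$ of $h$ exists, and it satisfies
$\pi_R(h+p)\ge\pi_R(h)-\mu(p)$ for all selfadjoint $p$ \cite[\S3]{Hi}.
\item[(II)] Suppose that the $*$-moments of some uniformly bounded random
matrices converge in probability to constants. Then independent Ginibre matrices,
independent of them, converge jointly with them to a circular family free from
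them \cite{V1}.
\item[(III)] On a complete Riemannian manifold, a probability measure
$e^{-\rho}\,\mathrm{vol}$ with $\mathrm{Ric}+\mathrm{Hess}\,\rho\ge c>0$ satisfies
a logarithmic Sobolev inequality with a constant depending only on $c$. Such an
inequality implies Gaussian concentration, Talagrand's transportation inequality,
and exponential decay of relative entropy along the Langevin diffusion
\cite[Chapters 5 and 9]{BGL}.
\item[(IV)] Consider equations $dz=b(z)\,dt+\sigma(z)\,dB$ indexed by $n$. Assume
that $b$ and $\sigma$ are Lipschitz uniformly in $n$, the latter for the
Hilbert--Schmidt norm, and that $|b(0)|$, $\|\sigma\|_\HS$ and $\|z_0\|_{L^2}$ are
$O(n)$. By Gronwall's lemma, up to time $T$ the solution is $C_T$-Lipschitz in
$z_0\in L^2$, and the Euler scheme of step $\delta$ has $L^2$-error at most
$C_Tn\sqrt\delta$. Here $C_T$ is independent of $n$.
\item[(V)] If $A\subset M$ is diffuse, then $A'\cap(M*M_1)\subset M$ \cite{P1}. If
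$Q\subset M$ are II$_1$ factors with $Q'\cap M=\bC$, then $Q^\omega$ contains a
Haar unitary free from any given separable subalgebra of $M^\omega$ \cite{P2}.
\end{itemize}

\section{Circled plurisubharmonic potentials}

From now on $N=2d$ and $Z_j:=X_{2j-1}+iX_{2j}$. We give $E_n:=M_n^d$ the inner
product $\<v,w\>:=n\sum_j\Tr v_j^*w_j$ and the associated norm $|\cdot|$. For a
function $f$ on $E_n$, $D_vf$ is the derivative along $v$ and $\bar\partial f$ is
the vector $(\partial f/\partial\bar z_k)_k$ in orthonormal coordinates. The
\emph{Levi operator} $f''$ is given by
$$
\<v,f''v\>=\tfrac14\bigl(D_v^2f+D_{iv}^2f\bigr).
$$
We call $f$ \emph{circled} if $f(e^{i\theta}z)=f(z)$.

\begin{definition}\label{D-2.1}
A polynomial $h=\sum_jZ_j^*Z_j+W$ with $W=W^*$ is a \emph{circled
plurisubharmonic potential} if, for every $n$, the function $\tr_nW$ on $E_n$ is
circled and has a positive semidefinite Levi operator.
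\end{definition}

A convex function of a holomorphic map is plurisubharmonic. Hence $W$ can be any
positive combination of terms $(\sum_kP_k^*P_k)^m$ with homogeneous
$P_k\in\bC\<Z_1,\dots,Z_d\>$. These potentials are in general far from convex. For
$W=\beta(Z_1Z_2)^*Z_1Z_2$ and real scalars we get $s^2+t^2+\beta s^2t^2$, whose
second derivative at $(s,s)$ along $(1,-1)$ is $4-4\beta s^2$.

We fix such an $h$ and a number $R\ge10$. Constants denoted by $C$ never depend on
$n$.

\begin{prop}\label{P-2.2}
There are constants $1\le L\le K$ and smooth circled functions $U=U_n$ on $E_n$
with the following properties.
\begin{itemize}
\item[(1)] $U=n^2\tr_nh$ where all $\|Z_j\|\le2R$.
\item[(2)] $\frac12\le U''\le K$, $|D_v^2U|\le K|v|^2$ and
$\|D_vU''\|_\HS\le K|v|$.
\item[(3)] $U_0:=U-L|z|^2$ has bounded derivatives of all orders, with
$|U_0|\le Kn^2$ and $|\nabla U_0|\le Kn$.
\item[(4)] On each operator norm ball, $\nabla U$ is a limit of $*$-polynomials in
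operator norm, uniformly in $n$.
\end{itemize}
\end{prop}

\begin{proof}
Put $r:=2R$. Choose an odd $\gamma\in C_c^\infty(\bR)$ with $\gamma(s)=s$ for
$|s|\le4r$. Choose an even smooth convex $\kappa$ with $\kappa=0$ on $[-r,r]$ and
$\kappa'(s)=2s$ for $|s|\ge2r$. For a matrix $Z$ let
$\hat Z:=\bigl(\begin{smallmatrix}0&Z\\Z^*&0\end{smallmatrix}\bigr)$, and let
$\gamma(Z)$ be the upper right corner of $\gamma(\hat Z)$. With $\Phi:=n^2\tr_nW$
define
$$
U(z):=|z|^2+\Phi(\gamma(z))+(L-1)\frac n2\sum_j\Tr\kappa(\hat Z_j).
$$
This function is circled and satisfies (1).

Up to a constant of size $O(n^2)$, $U_0$ is a fixed linear combination of terms
$n\Tr(\cdots)$ whose factors are $C_c^\infty$ functions of the $\hat Z_j$ and
scalar $2\times2$ matrices. By the Fourier inversion and Duhamel formulas, its
derivative along $v_1,\dots,v_k$ is an integral, against a finite measure
independent of $n$, of terms $n\Tr(a_1\hat v_1\cdots a_k\hat v_k)$. Here the $a_i$
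are contractions, and components of the $v_i$ occur in some order. The bilinear
form $(v_2,v_3)\mapsto n\Tr(a_1\hat v_1a_2\hat v_2a_3\hat v_3)$ has
Hilbert--Schmidt norm at most $C\|\hat v_1\|_\HS\|a_3\|_\HS\le C|v_1|$. For any
$L$, this gives (3), (4) and the upper bounds in (2).

It remains to choose $L$. Let $q_j$ be the spectral projection of $\hat Z_j$ for
the complement of $[-4r,4r]$, and put
$|v|_{\rm out}^2:=n\sum_j\|q_j\hat v_j\|_\HS^2$. The divided difference
$(\kappa'(s)-\kappa'(t))/(s-t)$ is nonnegative, and is at least $\frac12$ if
$|s|>4r$. So the second derivative of $\frac n2\sum_j\Tr\kappa(\hat Z_j)$ along
$v$ is at least $|v|_{\rm out}^2/4$.

The first and second divided differences of $\gamma$ on $[-4r,4r]$ are $1$ and
$0$. Thus $D\gamma$ is the identity, and $D^2\gamma$ vanishes, on vectors with
$|v|_{\rm out}=0$. The map $D\gamma$ and the bilinear forms $D^2\Phi(\gamma(z))$
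and $D\Phi(\gamma(z))\circ D^2\gamma$ are bounded independently of $n$, as above.
The chain rule therefore gives
$$
D_v^2(\Phi\circ\gamma)(z)\ge(D_v^2\Phi)(\gamma(z))-C|v|\,|v|_{\rm out},
$$
and so $D_v^2U(z)\ge(2-C^2/(L-1))|v|^2+(D_v^2\Phi)(\gamma(z))$. Add the same
inequality for $iv$ and use $\Phi''\ge0$. We get $U''\ge\frac12$ when
$L\ge1+C^2$.
\end{proof}

We denote by $\mu_n$ the probability measure on $E_n$ with density proportional
to $e^{-U}$.

\section{K\"ahler potential $\ph$ associated with $U$}

Write $D_z$ for the derivative along the position vector, and consider
\begin{equation}\label{F-3.1}
\partial_t\ph_t=\log\det\ph_t''-\tfrac12D_z\ph_t+U,\qquad\ph_0=L|z|^2.
\end{equation}
Put $g_t:=\ph_t''$ and $\Box f:=\partial_tf-\Tr(g_t^{-1}f'')+\frac12D_zf$.
Differentiation along constant real or complex vector fields $a,b$ gives
\begin{equation}\label{F-3.2}
\Box\ph_a=U_a-\tfrac12\ph_a,\qquad
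\Box\ph_{ab}=U_{ab}-\ph_{ab}-\Tr(g^{-1}g_ag^{-1}g_b).
\end{equation}

\begin{thm}\label{T-3.1}
Equation \eqref{F-3.1} has a smooth circled solution for all $t\ge0$, and
\begin{itemize}
\item[(1)] $\frac12\le g_t\le K$;
\item[(2)] $\|D_vg_t\|_\HS\le C|v|$ and $|D_v^2\ph_t|\le C|v|^2$;
\item[(3)] $\|g_{t+\delta}(z)-g_t(z)\|_\HS\le C\sqrt\delta\,(n+|z|)$ for
$0\le\delta\le1$;
\item[(4)] $|\nabla\partial_t\ph_t|\le Cne^{-t/4K}$.
\end{itemize}
\end{thm}

\begin{proof}
In the coordinates $y=e^{-t/2}z$, the function $\psi=\ph_t-L|z|^2$ has to solve
$$
\partial_t\psi=\log\det(L+e^{-t}\psi'')+U_0(e^{t/2}y),\qquad\psi|_{t=0}=0.
$$
Parabolic theory in H\"older spaces gives, for a short time, a unique solution
with all spatial derivatives bounded and $g$ uniformly positive. It is circled by
uniqueness. We prove the estimates on its interval of existence, using the maximum
principle for functions of polynomial growth. They make the coefficients of the
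differentiated equation uniformly elliptic and Lipschitz in space. Schauder
estimates \cite{Lo} then bound all spatial derivatives on finite time intervals,
so the solution is global.

(1) For a unit vector $e$, \eqref{F-3.2} gives $\Box\<e,ge\>\le K-\<e,ge\>$,
whence $g\le K$. Put $A:=g^{-1}$ and sum over a $g$-orthonormal frame at the
given point. Then
$$
\Box A=-A(\Box g)A-A\sum_j(g_jAg_{\bar j}+g_{\bar j}Ag_j)A.
$$
Both sums are positive semidefinite. By the symmetry of third derivatives, one of
them equals the matrix $(\Tr(Ag_aAg_{\bar b}))$ occurring in $\Box g$. Hence
$\Box A\le A-AU''A\le A-\frac12A^2$. So $a:=\<e,Ae\>$ satisfies
$\Box a\le a-\frac12a^2$, and $a\le2$.

(2) We use Calabi's computation in the form of \cite{PSS}, but leave one index
uncontracted; this is what removes the dimension. Regard $g$, $\theta:=U''$ and
the Euclidean metric $g_E$ of $E_n$ as tensors, written in the coordinates $y$.
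Then
$$
\partial_tg=-\mathrm{Ric}(g)+\theta,\qquad g_E=e^t\sum_l|dy^l|^2,\qquad
\Box=\partial_t-\Delta_g.
$$
In this part and in (4), norms and covariant derivatives refer to $g$. Put
$\cD:=\partial_t-g^{\bar qp}\nabla_p\nabla_{\bar q}$. For a tensor $s$ with only
holomorphic indices we have Bochner's formula
\begin{equation}\label{F-3.3}
\Box|s|^2=2\Re\<s,\cD s\>-|\nabla s|^2-|\bar\nabla s|^2+\<s,\theta\cdot s\>,
\end{equation}
where $\theta$ acts on upper indices with a plus sign and on lower ones with a
minus sign. Indeed, the Ricci terms from commuting $\nabla_p$ and
$\nabla_{\bar q}$ cancel those from $\partial_tg$.

Let $\Gamma_{ij}^k=g^{\bar lk}\partial_ig_{j\bar l}$ be the difference between the
connections of $g$ and $g_E$. We have
$\partial_t\Gamma_{ij}^k=\nabla_i(-\mathrm{Ric}+\theta)_j^k$ and
$\nabla_{\bar q}\Gamma_{ij}^k=-R_{i\bar qj}{}^k$. The Bianchi identity then gives
$\cD\Gamma_{ij}^k=\nabla_i\theta_j^k$.

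Take a unit $(1,0)$-vector $e$ at a point of space-time. Extend it so that
$\nabla e=\bar\nabla e=0$ and $\cD e=0$ at that point; the last condition just
prescribes $\partial_te$. Let $\Gamma(e):=\Gamma_{ij}^ke^i$. By (1) and
Proposition \ref{P-2.2}\,(2), $|\nabla_e\theta|\le C(1+|\Gamma(e)|)$. We apply
\eqref{F-3.3} to $\Gamma(e)$, to $e$, and to the functions $dy^l(e)$, which satisfy
$\cD(dy^l(e))=0$ and $\nabla_j(dy^l(e))=-\Gamma(e)_j^l$ at the point. This gives
\begin{gather*}
\Box|\Gamma(e)|^2\le C_1(1+|\Gamma(e)|^2),\qquad\Box|e|^2=\theta(e,e)\ge0,\\
\Box g_E(e,e)\le2-K^{-1}|\Gamma(e)|^2.
\end{gather*}
As $|e|^2$ has vanishing gradient at the point, the quotient
$$
F:=\bigl(|\Gamma(e)|^2+K(C_1+1)g_E(e,e)\bigr)/|e|^2
$$
satisfies $\Box F\le C-F$ there. The maximum of $F$ over all directions is
therefore a viscosity subsolution of the same inequality. Since $\Gamma=0$ at
$t=0$, it is bounded by $C$. In view of (1), this is the first estimate in (2).
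Now \eqref{F-3.2} shows $|(\Box+1)D_v^2\ph|\le C|v|^2$, which gives the second.

(3) By \eqref{F-3.2} and (2), $\Box g$ is bounded in operator norm, so
$\|\Box g\|_\HS\le Cn$. Let $z_s$ solve
$dz_s=-\frac12z_s\,ds+g_{t+\delta-s}(z_s)^{-1/2}dB_s$ with $z_0=z$. Here and below
$B$ is a complex Brownian motion with $\bE|\<e,B_s\>|^2=s|e|^2$. It\^o's formula
gives $\|g_{t+\delta}(z)-\bE g_t(z_\delta)\|_\HS\le C\delta n$. Now use (2) and
$\bE|z_\delta-z|\le C\sqrt\delta\,(n+|z|)$.

(4) The function $f:=\partial_t\ph_t$, taken at fixed $z$, satisfies $\Box f=0$.
Hence $\cD(\partial f)=0$, and \eqref{F-3.3} yields
$\Box|\partial f|^2\le-|\partial f|^2/2K$. Initially $f=U_0+\text{const}$, so (4)
follows from Proposition \ref{P-2.2}\,(3).
\end{proof}

By (4), $\ph:=\lim_{t\to\infty}(\ph_t-\ph_t(0))$ exists and
\begin{equation}\label{F-3.4}
|\nabla\ph_t-\nabla\ph|\le Cne^{-t/4K}.
\end{equation}
By Ascoli's theorem $g_t\to g:=\ph''$ locally uniformly, and (1) and (2) hold for
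$\ph$. Passing to the limit in \eqref{F-3.1}, we obtain
\begin{equation}\label{F-3.5}
\rho:=\tfrac12D_z\ph=\log\det g+U+c_n.
\end{equation}
Evaluation at $0$ shows $|c_n|\le Cn^2$, and elliptic regularity shows that $\ph$
is smooth. The function $\sigma:=g^{-1/2}$ is Lipschitz for $\|\cdot\|_\HS$
uniformly in $n$, so (IV) applies to
\begin{equation}\label{F-3.6}
dz_t=-\tfrac12z_t\,dt+\sigma(z_t)\,dB_t.
\end{equation}

\begin{prop}\label{P-3.2}\
\begin{itemize}
\item[(1)] The diffusion \eqref{F-3.6} is reversible for $\mu_n$.
\item[(2)] $\mu_n$ satisfies the Euclidean logarithmic Sobolev inequality with a
constant independent of $n$.
\item[(3)] $\mu_n(\|Z_j\|>2s)\le9^{4n}e^{-ns^2/2}$ for $s>0$. In particular,
$\mu_n(\|Z_j\|>10)\le e^{-3n}$.
\end{itemize}
\end{prop}

\begin{proof}
By \eqref{F-3.5}, $\mu_n$ is proportional to $e^{-\rho}\,\mathrm{vol}_g$. Since
$\ph$ is circled, $\rho=\sum z_j\ph_j=\sum\bar z_j\ph_{\bar j}$, and so
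$g^{-1}\bar\partial\rho=z$. Thus the generator $\Tr(g^{-1}f'')-\frac12D_zf$ of
\eqref{F-3.6} is a constant multiple of the weighted Laplacian of the complete
K\"ahler metric $g$. This proves (1).

The gradient of $\rho$ is a holomorphic vector field, so $\mathrm{Hess}\,\rho$ is
Hermitian. Hence $\mathrm{Ric}+\mathrm{Hess}\,\rho$ corresponds to
$-(\log\det g)''+\rho''=U''\ge g/2K$. Now (2) follows from (III) and
$g\ge\frac12$.

For a unit vector $e$, the integral $\int_0^te^{-(t-s)/2}\Re\<e,\sigma\,dB_s\>$
has quadratic variation at most $1$. Letting $t\to\infty$ in the stationary
solution gives $\mu_n(\Re\<e,z\>>s)\le e^{-s^2/2}$. For unit vectors
$\xi,\eta\in\bC^n$ this reads $\mu_n(\Re\,\xi^*Z_j\eta>s)\le e^{-ns^2/2}$. Let
$\xi,\eta$ run over a $\frac14$-net with at most $9^{2n}$ points to get (3).
\end{proof}

\section{Equilibrium tracial state $\mu_h$}

Let $\partial_i$ denote the free difference quotient with respect to $X_i$.

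\begin{prop}\label{P-4.1}\
\begin{itemize}
\item[(1)] Under $\mu_n$, and under $\lambda_{R,n}^h$, all moments converge in
probability to those of a tracial state $\mu_h$. This state is independent of
$R\ge10$.
\item[(2)] The upper limit in \eqref{F-1.1} is a limit, and $\mu_h$ is the only
equilibrium state of $h$.
\item[(3)] $(\mu_h\otimes\mu_h)(\partial_ip)=\mu_h(\xi_ip)$ for all polynomials
$p$, where $\xi_i$ is the cyclic derivative of $h$ with respect to $X_i$.
\end{itemize}
\end{prop}

\begin{proof}
(1) For a polynomial $p$, the function $F(z):=\tr_np(\gamma(z))$ is bounded and
$C/n$-Lipschitz. Run the Euclidean Langevin diffusion for $\mu_n$, starting from
the Gaussian measure with density proportional to $e^{-L|z|^2}$. The initial
relative entropy is at most $2Kn^2$. By Proposition \ref{P-3.2}\,(2) and (III),
the mean of $F$ at time $t$ is within $Ce^{-t/C}$ of $\int F\,d\mu_n$. By (IV) it
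is within $C_t\sqrt\delta$ of the mean for the Euler scheme. The latter converges
as $n\to\infty$, by (II) and Proposition \ref{P-2.2}\,(4). So $\int F\,d\mu_n$ has
a limit $\mu_h(p)$.

By Proposition \ref{P-3.2}\,(3), all $\|Z_j\|\le10$ with probability tending to
$1$. Moreover $\lambda_{R,n}^h$ is $\mu_n$ conditioned on $\{\|X_i\|\le R\}$, a
set which contains this event and on which $F=\tr_np$. Gaussian concentration
gives (1), and also
\begin{equation}\label{F-4.1}
\lambda_{R,n}^h\bigl(|\tr_np-\mu_h(p)|>\eps\bigr)\le e^{-\eps^2n^2/C_p}
\quad\text{for large $n$}.
\end{equation}

(2) Replace $W$ by $\beta W$, $0\le\beta\le1$. The $\beta$-derivative of the
bracket in \eqref{F-1.1} is minus the Gibbs mean of $\tr_nW$. It is uniformly
bounded and converges by (1). At $\beta=0$ the integral is asymptotic to a
Gaussian one, so the limit exists. By \eqref{F-4.1},
$\pi_R(h+tp)\le\pi_R(h)-t\mu_h(p)+o(t)$ as $t\to0$. Together with (I), this forces
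every equilibrium state to equal $\mu_h$.

(3) Integrate by parts with respect to $\mu_n$ and let $n\to\infty$, using (1) and
Proposition \ref{P-3.2}\,(3).
\end{proof}

We write $\cM_h$ for the von Neumann algebra of the GNS representation of $\mu_h$.

\section{Large $n$ limit of the metric $g$}

The function $g$ was obtained separately for each $n$, and so far it need not have
anything to do with noncommutative polynomials. We now show that it does.

Take a filtered probability space $(\Omega,\cF_t)$ that carries, for each $n$, an
$\cF_0$-measurable sample of $\mu_n$ and a Brownian motion in $E_n$. Fix a free
ultrafilter $\omega$, and form the following ultraproducts:
\begin{itemize}
\item[(a)] $\cM$, that of the algebras $L^\infty(\Omega)\otimes M_n$ with traces
$\bE\tr_n$;
\item[(b)] $\cH\supset L^2(\cM)^d$, that of the Hilbert spaces $L^2(\Omega;E_n)$
with norms $n^{-1}(\bE|x|^2)^{1/2}$;
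\item[(c)] $\cB$, that of the algebras $L^\infty(\Omega)\otimes\mathrm{End}(E_n)$,
with the trace $\hat\tau:=\lim_\omega n^{-2}\bE\Tr$ of total mass $d$.
\end{itemize}
An element is called $\cF_t$-measurable if it has such representatives. The
samples and Brownian motions define $Z,B_t\in\cM^d$. By (II), $B$ is a circular
Brownian motion free from $Z$. Hence, for $t>0$,
$$
\cN_t:=W^*(Z,B_s:s\le t)=\cM_h*\cL_t,\qquad\cL_t:=W^*(B_s:s\le t)\cong\LF.
$$
By Theorem \ref{T-3.1}, $\bar\partial\ph_t$ and $\bar\partial\ph$ induce Lipschitz
maps $\cH\to\cH$, while $g_t$, $g$ and $\sigma$ induce maps $\cH\to\cB$ that are
Lipschitz for $\|\cdot\|_2$. For a von Neumann subalgebra $P\subset\cM$, let
$P^e\subset\cB$ be the von Neumann algebra generated by the scalar $d\times d$
matrices and the left and right multiplications by elements of $P$.

\begin{lemma}\label{L-5.1}
Let $P\subset\cN_t$. Let $G$ be given by standard complex Gaussian vectors of
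$E_n$ independent of $\cF_t$, and put $P_1:=W^*(P,G)$. Let $y\in\cH$ and
$T\in\cB$ be $\cF_t$-measurable. Then $\|TG\|=\|T\|_2$, $TG\perp y$, and
\begin{itemize}
\item[(1)] if $T\in P^e$, then $TG\in L^2(P_1)^d$;
\item[(2)] if $y\perp L^2(P)^d$, then $y\perp L^2(P_1)^d$;
\item[(3)] if $T\perp P^e$, then $TG\perp L^2(P_1)^d$.
\end{itemize}
\end{lemma}

\begin{proof}
The first two claims follow from independence, and (1) follows by approximating
$T$ in $\|\cdot\|_2$. Let $p,q$ be monomials in $G$, $G^*$ and elements of $P$.
Put $p^\circ:=p-E_Pp$, and let $G'$ be an independent copy of $G$. The normalized
traces of representatives of elements of $\cN_t$ converge in probability to
constants. So (II) gives $\tr_n(p^\circ(G)^*p^\circ(G'))\to0$ in probability along
$\omega$. The squared normalized $2$-norms of $\bE[p^\circ|\cF_t]$ and
$\bE[p^\circ\otimes q|\cF_t]$ are
$$
\bE\tr_n(p^\circ(G)^*p^\circ(G'))\quad\text{and}\quad
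\bE\bigl[\tr_n(p^\circ(G)^*p^\circ(G'))\tr_n(q(G)^*q(G'))\bigr],
$$
and both tend to $0$. Thus, in the ultraproducts, $\bE[p|\cF_t]=E_Pp$ and
$\bE[p\otimes q|\cF_t]=E_Pp\otimes E_Pq$. The first identity gives (2).

For a $d$-tuple $p$ of polynomials, Gaussian integration by parts gives
$\<TG,p\>=\hat\tau(T^*J)$, where $J$ is the holomorphic Jacobian of $p$ in $G$.
The entries of $J$ are sums of maps $v\mapsto p'vp''$. The second identity shows
$\bE[J|\cF_t]\in P^e$, and (3) follows.
\end{proof}

\begin{thm}\label{T-5.2}
If $P\subset\cN_t$ and $x\in L^2(P)^d$, then $\bar\partial\ph(x)\in L^2(P)^d$ and
$g(x)\in P^e$.
\end{thm}

\begin{proof}
Fix $T>0$ and let $\delta=T/m$ be small. Constants may now depend on $\|x\|$. Put
$G_k:=\delta^{-1/2}(B_{t+(k+1)\delta}-B_{t+k\delta})$ and
$P_k:=W^*(P,G_0,\dots,G_{k-1})$. Starting from $x_0:=x$, define
$$
H_k:=g_{T-k\delta}(x_k),\quad\sigma_k:=(E_{P_k^e}H_k)^{-1/2},\quad
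x_{k+1}:=(1-\tfrac\delta2)x_k+\sqrt\delta\,\sigma_kG_k.
$$
Then $\|x_k\|\le C$, and $x_k\in L^2(P_k)^d$ by Lemma \ref{L-5.1}\,(1). Put
$y_k:=\bar\partial\ph_{T-k\delta}(x_k)$, and let $y_k^\perp$ be its component
orthogonal to $L^2(P_k)^d$. Put $T_k:=(H_k-E_{P_k^e}H_k)\sigma_k$, so that
$T_k\perp P_k^e$. We compare $a_k:=\|y_k^\perp\|$ and $b_k:=\|T_k\|_2$.

Apply It\^o's formula to $\bar\partial\ph_{T-k\delta-s}$ along the path
$(1-\frac s2)x_k+\sigma_k(B_{t+k\delta+s}-B_{t+k\delta})$, $0\le s\le\delta$, and
use the first identity in \eqref{F-3.2}. The covariance of this path is
$\sigma_k^2$ rather than $g^{-1}$. This adds to the drift a vector whose component
along a unit vector $e$ is $\Tr((\sigma_k^2-g^{-1})\partial_{\bar e}g)$. By
Theorem \ref{T-3.1}\,(2) its length is at most $C\|\sigma_k^2-g^{-1}\|_\HS$. So, by
(2) and (3) of that theorem, its norm in $\cH$ is at most $C(b_k+\sqrt\delta)$.
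Freezing the other terms of the drift at $s=0$ changes them by $O(\sqrt\delta)$.
Consequently
$$
\bE[y_{k+1}|\cF_{t+k\delta}]
=(1+\tfrac\delta2)y_k-\delta\,\bar\partial U(x_k)+O(\delta b_k+\delta^{3/2}).
$$
Since $\bar\partial U(x_k)\in L^2(P_k)^d$ by Proposition \ref{P-2.2}, we get
\begin{equation}\label{F-5.1}
\Re\<y_k^\perp,y_{k+1}\>\ge a_k^2-C\delta a_kb_k-C\delta^{3/2}.
\end{equation}
Gaussian integration by parts and $\|H_{k+1}-H_k\|_2\le C\sqrt\delta$ give
\begin{equation}\label{F-5.2}
\<T_kG_k,y_{k+1}\>=\sqrt\delta\,\hat\tau(T_k^*H_{k+1}\sigma_k)
=\sqrt\delta\,b_k^2+O(\delta).
\end{equation}
By Lemma \ref{L-5.1}, $\eta:=y_k^\perp+\sqrt\delta\,T_kG_k$ is orthogonal to
$L^2(P_{k+1})^d$, and $\|\eta\|^2=a_k^2+\delta b_k^2$. Hence \eqref{F-5.1} and
\eqref{F-5.2} imply
\begin{align*}
a_{k+1}^2\ge2\Re\<\eta,y_{k+1}\>-\|\eta\|^2
&\ge a_k^2+\delta b_k^2-C\delta a_kb_k-C\delta^{3/2}\\
&\ge(1-C'\delta)a_k^2-C\delta^{3/2}.
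\end{align*}
But $y_m=Lx_m$, so $a_m=0$. Therefore $a_0^2\le C_T\sqrt\delta$. As $a_0$ does not
depend on $\delta$, we have $\bar\partial\ph_T(x)\in L^2(P)^d$. The first assertion
follows from \eqref{F-3.4}.

Now perform a single step with $\ph$ in place of every $\ph_s$. By the first
assertion $y_1\in L^2(P_1)^d$, so the left side of \eqref{F-5.2} vanishes. Letting
$\delta\to0$ gives $b_0=0$, that is, $g(x)\in P^e$.
\end{proof}

\section{Isomorphism $\cM_h*\LF\cong\LF$}

Let $Z_t\in\cM^d$ be given by the stationary solutions of \eqref{F-3.6} with
$Z_0=Z$.

\begin{lemma}\label{L-6.1}
For $T>0$ there is an automorphism of $\cN_T$ taking $Z$ to $Z_T$.
\end{lemma}

\begin{proof}
By Theorem \ref{T-5.2} and Lemma \ref{L-5.1}\,(1), the Euler scheme stays in
$L^2(\cN_t)^d$ up to time $t$. So (IV) gives
$P_t:=W^*(Z_s:s\le t)\subset\cN_t$. The map $s\mapsto\sigma(Z_s)^{-1}\in P_s^e$ is
$\|\cdot\|_2$-continuous. Approximate it by a step function $T_s$ whose entries are
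finite sums of maps $v\mapsto avb$ with $a,b\in P_s$. Then
$$
\int_0^tT_s\,(dZ_s+\tfrac12Z_s\,ds)=\int_0^tT_s\sigma(Z_s)\,dB_s.
$$
The left side lies in $L^2(P_t)^d$, and the right side approximates $B_t$. Thus
$P_T=\cN_T$. By Proposition \ref{P-3.2}\,(1), the assignment $Z_t\mapsto Z_{T-t}$
preserves joint moments, so it defines the required automorphism.
\end{proof}

We recall the factorization theorem of \cite{WM,Ar} in the simple form needed.
Integrals over the unit circle $\bT$ are normalized.

\begin{lemma}\label{L-6.2}
Let $(Q,\tau)$ be a separable tracial von Neumann algebra, and let $H:\bT\to Q$ be
measurable with $\frac12\le H\le K$. There is a bounded holomorphic $Q$-valued
function $s$ on the unit disc, with bounded holomorphic inverse, such that
$ss^*=H^{-1}$ a.e.\ on $\bT$. Moreover
$\tau\log s(0)s(0)^*=\int_\bT\tau\log ss^*$.
\end{lemma}

\begin{proof}
The Toeplitz operator $\mathcal T$ with symbol $H$ on the Hardy space
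$H^2(\bT;L^2(Q))$ satisfies $\frac12\le\mathcal T\le K$. Put
$F:=\mathcal T^{-1}1$, so that $HF-1$ has only negative frequencies. The positive
function $F^*HF$ has no positive frequencies, hence is the constant $c=F(0)$.
Since $\mathcal T$ commutes with right multiplications, $K^{-1}\le c\le2$. Put
$s:=Fc^{-1/2}$. Then $H^{1/2}s$ is a.e.\ an isometry, hence a unitary, and
$s^{-1}=c^{-1/2}(HF)^*$ has no negative frequencies. Finally, $\tau\log ss^*$ is
bounded and harmonic, being twice the real part of a primitive of
$\tau(s^{-1}s')$.
\end{proof}

The next proposition is the heart of the paper.

\begin{prop}\label{P-6.3}
For every $\eps>0$ there is an automorphism $\alpha$ of $\cM_h*\LF$ such that
$\alpha(Z)$ is within $\eps$ of $\LF^d$ in the $2$-norm.
\end{prop}

\begin{proof}
For $x\in\cH$ put $\ph^\omega(x):=\lim_\omega n^{-2}\bE\ph(x)$, and define
$U^\omega$ likewise. For $z\in H^2(\bT;\cH)$ let $V(z):=\int_\bT\|z-z(0)\|^2$. The
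bounds on the Levi operators give
\begin{equation}\label{F-6.1}
\tfrac12V(z)\le\int_\bT f(z)-f(z(0))\le KV(z)
\qquad\text{for $f=\ph^\omega,\ U^\omega$}.
\end{equation}
Indeed, for polynomial discs this is the submean inequality applied to
representatives, and the general case follows by continuity.

Let $x\in\cH$ and $s\in\cB$ be $\cF_t$-measurable, with $s$ invertible and
$\|s\|\le2$. Put $x^+:=(1-\frac\delta2)x+s(B_{t+\delta}-B_t)$. By It\^o's formula,
Theorem \ref{T-3.1}\,(2) and \eqref{F-3.5},
$$
\ph^\omega(x^+)-\ph^\omega(x)
=\delta\bigl[\hat\tau(g(x)ss^*)-\hat\tau\log g(x)-U^\omega(x)-c\bigr]
+O\bigl(\delta^{3/2}(1+\|x\|^2)\bigr),
$$
where $c:=\lim_\omega c_n/n^2$. Apply the inequality $b-\log b\ge1$ to
$b=s^*g(x)s$, and use the multiplicativity of the Fuglede--Kadison determinant.
We find
\begin{equation}\label{F-6.2}
\hat\tau(g(x)ss^*)-\hat\tau\log g(x)\ge d+\hat\tau\log ss^*,
\end{equation}
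with equality if $ss^*=g(x)^{-1}$.

Now fix $T$, $\delta=T/m$ and $0<\eps_0<1$. Let $a$ be an outer function with
$|a|=1$ on a half circle $I$ and $|a|=\eps_0$ on $\bT\setminus I$. Define discs
$z_k\in H^2(\bT;L^2(\cN_{k\delta})^d)$ by $z_0(\zeta):=a(\zeta)Z$ and
$$
z_{k+1}(\zeta):=(1-\tfrac\delta2)z_k(\zeta)
+s_k(\zeta)(B_{(k+1)\delta}-B_{k\delta}).
$$
Here $s_k$ is obtained from Lemma \ref{L-6.2} for $H(\zeta)=g(z_k(\zeta))$, which
lies in $\cN_{k\delta}^e$ by Theorem \ref{T-5.2}. The recursion gives
$\|z_k(\zeta)\|\le C$, uniformly in $T$, $\delta$ and $\eps_0$.

Put $\Theta_k:=\int_\bT\ph^\omega(z_k)-\ph^\omega(z_k(0))$. In computing
$\Theta_{k+1}-\Theta_k$ we have equality in \eqref{F-6.2} on $\bT$ and the
inequality at the centre. The terms $\hat\tau\log s_ks_k^*$ cancel by Lemma
\ref{L-6.2}. With \eqref{F-6.1} this leaves
$$
\Theta_{k+1}-\Theta_k
\le-\delta\Bigl(\int_\bT U^\omega(z_k)-U^\omega(z_k(0))\Bigr)+C\delta^{3/2}
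\le-\frac\delta{2K}\Theta_k+C\delta^{3/2}.
$$
Hence $V(z_m)\le C(e^{-T/2K}+\sqrt\delta)$. We can thus choose $\zeta_1\in I$ and
$\zeta_2\in\bT\setminus I$, outside the null sets where the boundary identities
fail, with
\begin{equation}\label{F-6.3}
\|z_m(\zeta_1)-z_m(\zeta_2)\|^2\le C(e^{-T/2K}+\sqrt\delta).
\end{equation}

For $i=1,2$, the element $O_k^i:=\sigma(z_k(\zeta_i))^{-1}s_k(\zeta_i)$ is a
unitary of $\cN_{k\delta}^e$. Represent it by $\cF_{k\delta}$-measurable unitaries
of $E_n$, and put $dB^i:=O_k^i\,dB$ on $[k\delta,(k+1)\delta]$. For each $n$ this
is again a Brownian motion. Lemma \ref{L-5.1}\,(1), applied to $O_k^i$ and to its
inverse, shows by induction on $k$ that
$$
W^*(Z,B_t^i:t\le k\delta)=\cN_{k\delta}.
$$
Also, $z_k(\zeta_i)$ is exactly the Euler scheme for \eqref{F-3.6} driven by $B^i$
and started at $a(\zeta_i)Z$.

Since $\mu_n$ is circled, both $(a(\zeta_1)Z,B^1)$ and $(Z,B^2)$ have the
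distribution of $(Z,B)$. So they are the images of $(Z,B)$ under automorphisms
$\alpha_1$ and $\alpha_2$ of $\cN_T$. The element $\alpha_1(Z_T)$ is the solution
driven by $B^1$ from $a(\zeta_1)Z$. By (IV) it is within $C_T\sqrt\delta$ of
$z_m(\zeta_1)$. Again by (IV), $z_m(\zeta_2)$ is within
$C_T(\sqrt\delta+\eps_0)$ of the Euler scheme driven by $B^2$ from $0$. By Theorem
\ref{T-5.2} and Lemma \ref{L-5.1}\,(1), the latter lies in
$L^2(W^*(B^2))^d=L^2(\alpha_2(\cL_T))^d$.

Choose first $T$ large, and then $\delta$ and $\eps_0$ small. By \eqref{F-6.3},
$\alpha_2^{-1}\alpha_1(Z_T)$ is within $\eps$ of $\cL_T^d$. Lemma \ref{L-6.1}
completes the proof.
\end{proof}

\begin{thm}\label{T-6.4}
$\cM_h*\LF\cong\LF$.
\end{thm}

\begin{proof}
Put $\cN:=\cM_h*\LF$. We claim that any finite set $F\subset\cN$ is arbitrarily
close to a subalgebra $\cL'\cong\LF$ such that $\cN=\cL'*\cN'$ with
$\cN'\cong\cN$.

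Write $\LF=\cL_a*\cL_b$ with both factors isomorphic to $\LF$, in such a way that
$F$ is close to a set of polynomials in $Z$, $Z^*$ and elements of $\cL_a$.
Proposition \ref{P-6.3}, applied to $\cM_h*\cL_b$, gives a decomposition
$\cM_h*\cL_b=\cM_h'*\cL_b'$ of the same type in which $Z$ is as close as we like to
$E_{\cL_b'}Z$. Then $F$ is close to $\cL_a*\cL_b'$. Moving a distant tail of the
free generators of $\cL_b'$ over to $\cM_h'$ proves the claim.

Apply the claim repeatedly to get $\cN=\cL^{(1)}*\dots*\cL^{(k)}*\cN^{(k)}$. Any
element of $\cN$ is close to a polynomial in elements of the first $k$ factors and
finitely many elements of $\cN^{(k)}$. So $\cL^{(k+1)}\subset\cN^{(k)}$ can be
chosen to bring the first $k$ terms of a fixed dense sequence within $1/k$ of
$\cL^{(1)}*\dots*\cL^{(k+1)}$. The free subalgebras $\cL^{(k)}\cong\LF$ then
generate $\cN$.
\end{proof}

\section{Isomorphism $\cM_h\cong\LF$}

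In this section $M=W^*(X_1,\dots,X_N)$ with $N\ge3$, and we only assume that
$(\tau\otimes\tau)(\partial_ip)=\tau(\xi_ip)$ for certain polynomials $\xi_i$. Each
$X_i$ then has a diffuse distribution \cite{V2}. We shall prove $M\cong M*\LF$.
The scheme, due to \cite{OA} in the case of free groups, is to find a flow which
hardly moves the generators but multiplies a long word by a new unitary.

Put $Q:=W^*(X_2,\dots,X_N)$. Let $\cA$ be the algebraic free product of $Q$ and
$\bC[x,(x\pm i)^{-1}]$, mapped to $M$ by $x\mapsto X_1$. The relation for
$\partial_1$ extends to $\cA$ by approximation. Consider derivations
$\fd:\cA\to\cA\otimes\cA$ that vanish on $Q$ and are \emph{real}, meaning that
$\fd(x)$ is fixed by $a\otimes b\mapsto b^*\otimes a^*$. Each has a
\emph{divergence}, that is, a selfadjoint $\zeta\in\cA$ with
$(\tau\otimes\tau)(\fd p)=\tau(\zeta p)$ for all $p$. Indeed, a term $a\otimes b$
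of $\fd(x)$ contributes
$$
b\xi_1a-b\,(\tau\otimes\id)(\partial_1a)-(\id\otimes\tau)(\partial_1b)\,a.
$$
Taking $p=1$ shows $\tau(\zeta)=0$.

Let $S$ be a standard semicircular element free from $M$. For a real polynomial
$q$, the derivation of $\bC[S]$ with $S\mapsto\frac12(q\otimes1+1\otimes q)$ has
divergence $Sq-(\tau\otimes\id)(\partial q)$, of degree $\deg q+1$. So every real
polynomial $Y$ in $S$ with $\tau(Y)=0$ is the divergence of a real derivation
$\fd'$. We write $(a\otimes b)\#y:=ayb$.

\begin{lemma}\label{L-7.1}
Define a derivation $D$ of $\cA*\bC[S]$ by $Da:=\fd(a)\#Y$ on $\cA$ and
$Db:=-\fd'(b)\#\zeta$ on $\bC[S]$. There is a one-parameter group of automorphisms
$\alpha_t$ of $M*W^*(S)$ with $\frac d{dt}\alpha_t(p)=\alpha_t(Dp)$.
\end{lemma}

\begin{proof}
We first show $\tau\circ D=0$. This functional vanishes on commutators. It also
vanishes on $\cA$ and on $\bC[S]$, since $Y$ and $\zeta$ are centred. It remains to
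consider $a_1b_1\cdots a_rb_r$ with centred letters. After a cyclic rotation,
differentiating some $a_j$ produces terms $\tau(a'Ya''w)$, where $w$ is a reduced
word of length $2r-1$ beginning and ending in $\bC[S]$. Reduced words of different
types are orthogonal, so such a term equals $\tau(a')\tau(a'')\tau(Yw)$. This is
zero unless $r=1$. The same applies to the $b_j$. For $r=1$ the two contributions
are $\tau(\zeta a_1)\tau(Yb_1)$ and its negative.

The $*$-derivation $D$ vanishes on $Q$. It sends $x$, $(x\pm i)^{-1}$ and $S$ to
polynomials in these and finitely many elements of $Q$. By the method of
majorants, $\sum_kt^kD^kp/k!$ converges absolutely in $M*W^*(S)$ for $|t|<t_0$,
with $t_0$ independent of $p$. It defines a trace-preserving $*$-homomorphism,
which extends to the von Neumann algebra. The group law holds for small times, and
we extend $\alpha_t$ by composition (compare \cite{V4}).
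\end{proof}

\begin{lemma}\label{L-7.2}
$Q'\cap M=\bC$. In particular, $Q$ and $M$ are II$_1$ factors.
\end{lemma}

\begin{proof}
Apply Lemma \ref{L-7.1} with $X_2$ in the role of $X_1$, $\fd=\partial_2$ and
$Y=S$. Then $\alpha_t(X_3)=X_3$ and $\alpha_t(X_2)=X_2+tS+O(t^2)$. Let
$p\in Q'\cap M$. As $\alpha_t(p)$ commutes with $X_3$, it lies in $M$ by (V).
Applying $\id-E_M$ to $[\alpha_t(p),\alpha_t(X_2)]=0$ gives
$[\alpha_t(p),S]=O(t)$. So $p$ commutes with $S$, and is a scalar by freeness.
\end{proof}

Let $f$ be the increasing function for which $f(S)$ is uniformly distributed on
$[-\pi,\pi]$. Then $c:=e^{if(S)}$ is a Haar unitary generating $W^*(S)$.

\begin{lemma}\label{L-7.3}
For every $\eps>0$ there are an automorphism $\theta$ of $M*W^*(S)$ and a unitary
$w\in M$ with $\|\theta(X_i)-X_i\|_2<\eps$ for all $i$ and
$\|\theta(w)-c\|_2<4\eps$.
\end{lemma}

\begin{proof}
Fix a centred real polynomial $Y$ with $\|Y-f(S)\|_2<\eps$, and a corresponding
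$\fd'$. Put $v:=(x-i)(x+i)^{-1}$ and $\fd_0(x):=\frac12(x+i)\otimes(x-i)$. Then
$\fd_0(v)=i\,1\otimes v$. Let $\zeta_0$ be the divergence of $\fd_0$. For unitaries
$u_1,\dots,u_l\in Q$, to be chosen below, define
$$
w:=\prod_{k=1}^lu_kvu_k^{-1},\qquad
p_k:=\Bigl(\prod_{j<k}u_jvu_j^{-1}\Bigr)u_k,
$$
with the factors in increasing order. Then
$$
\fd_0(w)=i\sum_kp_k\otimes p_k^{-1}w,\qquad
\fd_0(p_k)=i\sum_{j<k}p_j\otimes p_j^{-1}p_k.
$$
We evaluate elements of the free group $\bF_l$ at $(p_1,\dots,p_l)$. By the
Leibniz rule, each $a\in\bF_l$ satisfies
$\fd_0(a)=i\sum_{e\in\bF_l}m_a(e)\,e\otimes e^{-1}a$, with finitely many nonzero
integers $m_a(e)$ that do not depend on the $u_k$. Define a real derivation $\fd_a$
by $\fd_a(x):=\frac12(x+i)a\otimes a^{-1}(x-i)$, so that
$\fd_a(p)\#y=\fd_0(p)\#(aya^{-1})$. Expanding $(\tau\otimes\tau)\fd_0(apa^{-1})$
shows that its divergence is
$$
\zeta_a=a^{-1}\Bigl(\zeta_0-i\sum_em_a(e)
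\bigl(\tau(e)e^{-1}-\tau(e^{-1})e\bigr)\Bigr)a.
$$
For $b=\sum b(a)a\in\bR[\bF_l]$, take $\fd:=\sum b(a)\fd_a$ and
$\zeta:=\sum b(a)\zeta_a$ in Lemma \ref{L-7.1}. Put $Y_b:=\sum b(a)aYa^{-1}$ and
$\Sigma:=p_1+\dots+p_l\in\bR[\bF_l]$. Then
$$
DX_1=\tfrac12(X_1+i)Y_b(X_1-i),\qquad Dw=iY_{\Sigma b}\,w,\qquad
\|DY\|_2\le C_Y\|\zeta\|_2.
$$

Both $\|b\|_2$ and $\|\Sigma b-1\|_2$ can be made arbitrarily small in
$\ell^2(\bF_l)$. Indeed, $\Sigma/\sqrt l$ converges in $*$-moments to a circular
element, which has no kernel. So it suffices to take
$b=l^{-1}\Sigma^*q(\Sigma\Sigma^*/l)$, where the real polynomial $q$ makes $tq(t)$
close to $1$ in $L^2$ of the Marchenko--Pastur law, and then to take $l$ large.

By Lemma \ref{L-7.2} and (V), $Q^\omega$ contains Haar unitaries $u_1,\dots,u_l$
that are free from each other and from $M$. For this choice the $p_k$ are again
such a family. Therefore $\zeta_a=a^{-1}\zeta_0a$, these elements are mutually
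orthogonal, and so are the $aYa^{-1}$. Thus
$$
\|Y_b\|_2=\|b\|_2\|Y\|_2,\quad
\|Y_{\Sigma b}-Y\|_2=\|\Sigma b-1\|_2\|Y\|_2,\quad
\|\zeta\|_2=\|b\|_2\|\zeta_0\|_2.
$$
The left sides depend continuously on finitely many mixed moments of the $u_k$
with elements of $M$. We can therefore choose $l$, $b$ and then unitaries
$u_k\in Q$ such that $\|DX_1\|_2$, $\|DY\|_2$ and $\|Dw-iYw\|_2$ are all less than
$\eps$.

Now $\alpha_1$ fixes $Q$ and moves $X_1$ by less than $\eps$. Also
$\|\alpha_t(Y)-Y\|_2<\eps$ for $0\le t\le1$. Differentiating $e^{-itY}\alpha_t(w)$
gives $\|\alpha_1(w)-e^{iY}w\|_2<2\eps$, and so $\|\alpha_1(w)-cw\|_2<4\eps$. Let
$\beta$ be the automorphism which fixes $M$ and sends $c$ to $cw^{-1}$. Then
$\theta:=\beta\alpha_1$ has the required properties.
\end{proof}

\begin{prop}\label{P-7.4}
$M\cong M*\LF$.
\end{prop}

\begin{proof}
Let $c_1,c_2,\dots$ be the free Haar generators of $\LF$. Lemma \ref{L-7.3} gives
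unitaries $w_j\in M$ and automorphisms $\theta_j$ which fix $c_k$ for $k\ne j$,
nearly fix the $X_i$, and send $w_j$ close to $c_j$. Choosing them successively, we
can make $\theta_j$ nearly fix $w_1,\dots,w_{j-1}$ as well. Then
$\theta_1\cdots\theta_m$ nearly fixes the $X_i$ and sends each $w_j$, $j\le m$,
close to $c_j$. Hence there are automorphisms $\theta$ which move a given finite
subset of $M$ arbitrarily little, while $\theta(M)$ comes arbitrarily close to a
given finite subset of $M*\LF$.

Let $(y_j)$ be dense in $M*\LF$. Inductively choose such automorphisms
$\theta^{(k)}$ and elements $a_{jk}\in M$, $j\le k$, as follows. We require
$\theta^{(k)}$ to move the $X_i$ and all $a_{jk'}$ with $k'<k$ by less than
$2^{-k}$, and
$$
\|\theta^{(1)}\cdots\theta^{(k)}(a_{jk})-y_j\|_2<2^{-k}.
$$
The products converge pointwise on $M$ to a trace-preserving embedding $\Theta$
with $\|\Theta(a_{jk})-y_j\|_2\le2^{1-k}$. So $\Theta$ is onto.
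\end{proof}

\begin{thm}\label{T-7.5}
Let $d\ge2$, let $h$ be a circled plurisubharmonic potential in $Z_1,\dots,Z_d$,
and let $R\ge10$. Then $h$ has a unique equilibrium tracial state for $\pi_R$.
This state is the large $n$ limit of the Gibbs ensembles $\lambda_{R,n}^h$, and its
von Neumann algebra is isomorphic to $\LF$.
\end{thm}

\begin{proof}
The first two assertions are in Proposition \ref{P-4.1}. By part (3) of that
proposition, Proposition \ref{P-7.4} applies to $\cM_h$ with $N=2d\ge4$. Together
with Theorem \ref{T-6.4}, it gives $\cM_h\cong\cM_h*\LF\cong\LF$.
\end{proof}

The assumption $d\ge2$ is used only in this last section, so Theorem \ref{T-6.4}
holds for a single complex matrix as well. The two conditions in Definition
\ref{D-2.1} are needed throughout. Circular symmetry identifies the invariant
measure of \eqref{F-3.6} with the Gibbs measure. Plurisubharmonicity keeps the
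metric nondegenerate and contracts the discs. For an arbitrary potential, the
present method does not settle whether \eqref{F-1.1} is a limit.

\end{document}
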